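\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dif}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hor}{\mathscr H}
\newcommand{\Gen}{\mathscr L}
\newcommand{\En}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\dv}{div}

\title{Stochastic Completeness for Fractional Brownian Motion on Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
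\maketitle

\begin{abstract}
We study when the Cartan development of a fractional Brownian motion with Hurst parameter $H$ onto a complete Riemannian manifold exists for all time. For $H>1/2$ we prove that it does whenever the volume $V(r)$ of geodesic balls satisfies $\int^\infty (r/\log V(r))^{1/H-1}\dif r=\infty$, with no assumption on curvature. This test interpolates between Grigor'yan's theorem and that of Hopf and Rinow, and we show that it is sharp, down to the power of the logarithm. In particular Yau's theorem, by which a lower bound on the Ricci curvature prevents explosion, holds for all $H\ge1/2$. For $1/4<H<1/2$ it is false: we construct a complete surface of non-negative curvature, bi-Lipschitz to the plane, on which the development explodes almost surely for every such $H$. The volume test comes from a Gaussian estimate for equations with divergence-free coefficients, whose constants involve no derivatives of the coefficients.
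\end{abstract}

\section*{Introduction}

Cartan development turns a path in $\R^m$ into a path on an $m$-dimensional Riemannian manifold $M$. Applied to Brownian motion it gives the Eells--Elworthy--Malliavin construction, on which much of stochastic differential geometry rests. Rough path theory \cite{L98} frees the construction from semimartingales: geometric rough paths are developed in \cite{CDL15}, and non-geometric ones by Armstrong, Brigo, Cass and Rossi Ferrucci \cite{ABCR22}, whose calculus has since been extended to lower regularity \cite{Fer22,Con26}. In particular, one may develop a fractional Brownian motion (fBm) with any Hurst parameter $H>1/4$.

These constructions are local in time. It is pointed out in \cite[\S5]{ABCR22} that a development may explode, and that paper ends by proposing to extend Driver's integration by parts formula to Gaussian rough paths and to study the laws of developments. Behind such proposals lies a more basic question: does the geometry of $M$ govern a Gaussian development in the way it governs Brownian motion? The first thing to decide is whether the process exists for all time.

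For Brownian motion the answer is classical. Completeness of $M$ is not enough \cite{Aze74}, but a lower bound on the Ricci curvature is \cite{Yau78}, and so is Grigor'yan's condition $\int^\infty r\,\dif r/\log V(r)=\infty$ on the volume of balls \cite{Gri86}. The proofs use the heat equation or martingales. The non-explosion criteria known to us for rough differential equations (RDEs) \cite{Dri18,Wei18,BC20,LY25} are of a different kind. They are pathwise, and restrict the growth of derivatives of the coefficients, which for development means controlling the whole curvature tensor. Tail estimates for Gaussian RDEs \cite{CLL13,BGW26} likewise depend on such derivatives.

Our goal is to decide whether the theorems of Yau and Grigor'yan hold for fBm. We prove that for $H\ge 1/2$ the development does not explode, from any starting point, provided that
\begin{equation}\label{eq:test}
\int_1^\infty\Big(\frac{r}{\log(2+V(r))}\Big)^{\frac1H-1}\dif r=\infty .\tag{$*$}
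\end{equation}
At $H=1/2$ this is Grigor'yan's condition. At $H=1$, where fBm is a straight line and its development a geodesic, it is void, in agreement with the Hopf--Rinow theorem. It holds whenever $\mathrm{Ric}\ge-C(1+r)^{2H/(1-H)}$, and it is sharp. For $H<1/2$ both classical theorems fail, already on a surface of non-negative curvature which is bi-Lipschitz to the plane. Thus, in the range $H>1/4$ where the development is defined, \emph{Yau's theorem holds for fBm if and only if $H\ge1/2$}.

The proofs start from the known representations of fBm as a superposition of Ornstein--Uhlenbeck processes \cite{CC98,Mur11,HS19}. These enter as velocities if $H>1/2$ and as positions if $H<1/2$, and the difference turns out to be decisive. In the first case the high frequencies of fBm are the average of a forward and a backward Brownian motion. Since the flow preserves volume, the solution may be regarded as adapted in either direction of time, and its increments are controlled by two It\^o integrals. The forward--backward idea is due to Lyons and Zheng \cite{LZ88}. It was applied to non-explosion of symmetric diffusions in \cite{Tak89,HQ10}, and to non-reversible Markov processes in, among others, \cite{SVY00,GJ13}. In the second case the development is a limit of projections of \emph{symmetric} diffusions, and explosion reduces to a lower bound on their Dirichlet forms.

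The plan of the paper is the following. In Section~\ref{sec:rough} we recall what is needed about RDEs and set up the Ornstein--Uhlenbeck approximations.

In Section~\ref{sec:dev} we review development, and show that it is enough to consider almost every starting frame.

In Section~\ref{sec:test} we prove the Gaussian estimate and the volume test (Theorem~\ref{thm:main}). Both hold for arbitrary divergence-free vector fields, and so also cover the lower-dimensional developments and the connections with skew torsion considered in \cite{ABCR22}.

In Section~\ref{sec:sharp} we show that the test is sharp (Theorem~\ref{thm:sharp}). We borrow from hypocoercivity \cite{DMS15} the use of test functions linear in the velocity, and from \cite{BBP22} the principle that Fisher information can bound a rate of growth from below.

In Section~\ref{sec:cone} we construct the surface on which fBm with $H<1/2$ explodes (Theorem~\ref{thm:cone}).

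\section{Background on Gaussian rough paths}\label{sec:rough}

\subsection{Rough differential equations}
Let $B$ be an $\R^m$-valued fBm, with independent components and $\E|B^i_t-B^i_s|^2=|t-s|^{2H}$, where $1/4<H<1$. Let $\mathbf B$ be its canonical geometric lift \cite{CQ02,FV10}. Given smooth vector fields $F_1,\dots,F_m$ on a manifold $N$, the RDE
\begin{equation}\label{eq:rde}
\dif Y=F_i(Y)\,\dif\mathbf B^i,\qquad Y_0=y
\end{equation}
has a unique maximal solution on an interval $[0,\zeta)$, which leaves every compact set if $\zeta<\infty$. Repeated coordinate indices are summed.

The following facts are obtained by localising \cite[Ch.~10--11]{FV10}. Before $\zeta$ the solution is continuous in the driver, and smooth in $y$ and under translation of the driver by smooth paths. In particular, the exit time $\tau_D$ from a relatively compact open set $D$ is lower semicontinuous in the driver. If the $F_i$ are divergence-free for a smooth measure $\vol$, then $y\mapsto Y_t$ is a measure-preserving diffeomorphism of $\{\zeta>t\}$ onto its image. The measure $\vol\otimes\P$ always refers to the pair $(y,\mathbf B)$.

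\subsection{Superpositions of Ornstein--Uhlenbeck processes}
Let $H\neq1/2$. By scaling, there is $c_H>0$ such that
\begin{align*}
t^{2H}&=\int_0^\infty\Big(\int_0^t\!\!\int_0^te^{-\lambda|s-s'|}\dif s\,\dif s'\Big)\nu(\dif\lambda),&\nu(\dif\lambda)&=c_H\lambda^{1-2H}\dif\lambda,&&\text{if }H>1/2,\\
t^{2H}&=\int_0^\infty2(1-e^{-\lambda t})\,\nu(\dif\lambda),&\nu(\dif\lambda)&=c_H\lambda^{-1-2H}\dif\lambda,&&\text{if }H<1/2.
\end{align*}
For $n\ge1$ let $\lambda$ range over $\{2^{k/n}:-n^2\le k<n^2\}$, and put $c_\lambda=\nu([\lambda,2^{1/n}\lambda))^{1/2}$. Let $v=(v^\lambda)_\lambda$ be independent stationary $\R^m$-valued solutions of
\[
\dif v^\lambda=-\lambda v^\lambda\dif t+\sqrt{2\lambda}\,\dif W^\lambda .
\]
The process $v$ is reversible, and its invariant law $\gamma$ is standard Gaussian. Define
\begin{equation}
B^n_t=\int_0^t\sum_\lambda c_\lambda v^\lambda_s\,\dif s\quad(H>1/2),\qquad B^n_t=\sum_\lambda c_\lambda(v^\lambda_t-v^\lambda_0)\quad(H<1/2).
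\end{equation}
The first process is $C^1$. The second is a semimartingale, and we give it its Stratonovich lift.

Throughout, $\mu$ denotes an integer power of $2$. Constants $c,C$, and those implicit in $\asymp$, never depend on $n$ or $\mu$. As soon as $n>|\log_2\mu|$ we have
\begin{gather}
\sum_{\lambda<\mu}c_\lambda^2\le C\mu^{2-2H},\quad\sum_{\mu\le\lambda<2\mu}c_\lambda^2\asymp\mu^{2-2H},\quad\sum_{\lambda\ge\mu}\frac{c_\lambda^2}\lambda\le C\mu^{1-2H}\qquad(H>1/2),\label{eq:bands}\\
\sum_{\mu\le\lambda<2\mu}c_\lambda^2\asymp\mu^{-2H}\qquad(H<1/2).\label{eq:bands2}
\end{gather}
When $H>1/2$ we realise $B$ as a sum of independent Gaussian processes, one for each restriction of $\nu$ to an interval $[2^j,2^{j+1})$. For every $\mu$ this splits $B=B^{<\mu}+B^{\ge\mu}$ into independent parts, and $B^n$ is split in the same way.

\begin{lem}[Approximation]\label{lem:approx}
On bounded intervals the lift of $B^n$ converges in law to $\mathbf B$ in the $p$-variation topology, for $p>1/H$. If $1/2<H'<H$, then $(B^{n,<\mu},B^{n,\ge\mu})$ converges in law to $(B^{<\mu},B^{\ge\mu})$ in $C^1\times C^{H'}$.
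\end{lem}
\begin{proof}
The components of $B^n$ have stationary increments, whose variance $\sigma_n^2(t)$ is at most $2t^{2H}$ and tends to $t^{2H}$. The finite-dimensional distributions therefore converge, and the same holds for the two parts. For $H>1/2$ tightness follows from Kolmogorov's criterion, since also $\E|\dot B^{n,<\mu}_t-\dot B^{n,<\mu}_s|^2\le C\mu^{3-2H}|t-s|$.

For $H<1/2$ the function $\sigma_n^2$ is increasing and concave. By \cite[Theorem~10.9]{FH14} the covariance has $\frac1{2H}$-variation at most $C|t-s|^{2H}$ on $[s,t]^2$, and $\frac1{2H}<2$. Piecewise linear approximations then converge in the rough path metric at a rate independent of $n$ \cite[\S15.5]{FV10}. Together with convergence of the finite-dimensional distributions, this gives the claim.
\end{proof}

\section{Background on Cartan development}\label{sec:dev}

Let $M$ be a complete connected Riemannian manifold of dimension $m\ge2$. Let $\pi\colon OM\to M$ be its orthonormal frame bundle, and $\Hor_1,\dots,\Hor_m$ the fundamental horizontal vector fields of the Levi-Civita connection. They are divergence-free for the measure $\vol$ given by Riemannian volume on the base and Haar probability on the fibres. If $w$ is a vector field on $M$ and $\psi(u)=u^{-1}w(\pi u)$, then $\Hor_j\psi^i$ are the components of $\nabla w$ in the frame $u$, so that $\Hor_i\psi^i=\dv w$.

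\begin{defn}[Fractional Brownian motion on $M$]
Let $U$ solve $\dif U=\Hor_i(U)\,\dif\mathbf B^i$ with $\pi U_0=o$. We call $X=\pi U$ \emph{fBm on $M$ started at $o$}.
\end{defn}
By rotation invariance of $B$, the law $\P_o$ of $(X,\zeta)$ does not depend on the frame chosen above $o$.

\begin{rem}[Non-geometric lifts]
If $H>1/3$ one may also develop a non-geometric lift of $B$ whose geometrisation is $\mathbf B$. When $TM$ carries the horizontal or the Sasaki lift of the connection, the trace of this development is again $X$ \cite[\S5]{ABCR22}, so our results apply to it.
\end{rem}

\begin{lem}[Every starting point]\label{lem:every}
If $\zeta=\infty$ holds $\vol\otimes\P$-a.e., then $\P_o(\zeta=\infty)=1$ for every $o\in M$. The same is true with $\zeta<\infty$ in both places.
\end{lem}
\begin{proof}
Take $U_0$ uniform in $\pi^{-1}(o)$ and independent of $B$. Given $s>0$, let $h$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ on $[s,\infty)$. It lies in the Cameron--Martin space, so $B=B'+h\xi$ with $\xi$ a non-degenerate Gaussian vector in $\R^m$ independent of $B'$. The rough path $\mathbf B$ is the translate by $h\xi$ of the lift of $B'$, and its increments after time $s$ depend on $B'$ alone.

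For fixed $B'$, the map $(U_0,\xi)\mapsto U_s$ is smooth on $\{\zeta>s\}$, between manifolds of equal dimension. Let $J_t$ be the Jacobian of the flow. After composition with $J_s^{-1}$, the differential of this map is the identity on vertical vectors, and sends $\partial_{\xi_i}$ to
\[
\int_0^sJ_t^{-1}\Hor_i(U_t)\,h'(t)\,\dif t ,
\]
which tends to $\Hor_i(U_0)$ as $s\to0$. Hence the event $G_s$ that $\zeta>s$ and the differential is invertible has probability tending to $1$. Conditioning on $B'$, we see that on $G_s$ the joint law of $U_s$ and the increments of $\mathbf B$ after $s$ is absolutely continuous with respect to $\vol\otimes\P$. This pair determines whether $\zeta$ is finite, and we conclude by letting $s\to0$.
\end{proof}

Let $U^n$ be the horizontal development of $B^n$. The pair $(U^n,v)$ is a diffusion, which for $H>1/2$ is a relative of kinetic Brownian motion \cite{ABT15}. Put
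\[
Z_{\lambda,i}=\begin{cases}\partial_{v^\lambda_i}&H>1/2,\\ \partial_{v^\lambda_i}+c_\lambda\Hor_i&H<1/2,\end{cases}\qquad\Gamma(q)=\sum_{\lambda,i}\lambda\,(Z_{\lambda,i}q)^2,\qquad\mm=\vol\otimes\gamma .
\]
The generator is
\begin{equation}\label{eq:gen}
\Gen=\sum_{\lambda,i}\lambda\big(Z_{\lambda,i}^2-v^\lambda_iZ_{\lambda,i}\big)+\mathbf 1_{\{H>1/2\}}\sum_{\lambda,i}c_\lambda v_i^\lambda\Hor_i .
\end{equation}

\begin{lem}[Dissipation]\label{lem:diss}
Let $M$ be closed, and let $U^n_0$ be independent of $v$ with a smooth density $p_0$. Then $(U^n_t,v_t)$ has a smooth density $p_t\le\|p_0\|_\infty$ with respect to $\mm$. For every smooth convex $\Phi\ge0$ on $[0,\infty)$,
\[
\int_0^\infty\!\!\int\Phi''(p_t)\,\Gamma(p_t)\,\dif\mm\,\dif t\le\int\Phi(p_0)\,\dif\vol .
\]
\end{lem}
\begin{proof}
The flow preserves $\vol$ and $v$ is reversible. Therefore $p_t(u,v)=\E\,p_0(\widehat U_t)$, where $(\widehat U,\widehat v)$ is the same diffusion started at $(u,v)$, with $\Hor_i$ replaced by $-\Hor_i$ if $H>1/2$. Differentiating its flow shows that $p$ is smooth, and that each derivative grows at most exponentially in $|v|$, locally uniformly in $t$. This justifies integration by parts against $\gamma$, here and below. The adjoint of $Z_{\lambda,i}$ in $L^2(\mm)$ is $v^\lambda_i-Z_{\lambda,i}$, and the last term of \eqref{eq:gen} is a divergence-free vector field. Hence $\frac{\dif}{\dif t}\int\Phi(p_t)\dif\mm=-\int\Phi''(p_t)\Gamma(p_t)\dif\mm$.
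\end{proof}

Any bounded open subset of a complete manifold is isometric to an open subset of a closed one: double a larger smooth domain and extend the metric. Lemma~\ref{lem:diss} will be applied in this way.

\section{The volume test}\label{sec:test}

In this section $H>1/2$. We consider \eqref{eq:rde} with smooth vector fields which are divergence-free for a smooth measure $\vol$ on $N$, and a smooth function $f$ on $N$ such that
\[
\textstyle\sum_i(F_if)^2\le1 .
\]
Constants depend only on $H$ and $m$, unless indicated otherwise.

\begin{prop}[Forward--backward estimate]\label{prop:fb}
For every relatively compact open $D\subseteq N$, every $\mu$ and all $t,a>0$,
\[
(\vol\otimes\P)\Big(\tau_D>t,\ |f(Y_t)-f(Y_0)|>a+\int_0^t|\dot B^{<\mu}_s|\,\dif s\Big)\le4\,\vol(D)\exp\Big(-\frac{c\,a^2}{\mu^{1-2H}\,t}\Big).
\]
\end{prop}
\begin{proof}
For fixed $y$ the event is open in $(B^{<\mu},B^{\ge\mu})\in C^1\times C^{H'}$. By Lemma~\ref{lem:approx} and Fatou's lemma it is enough to treat the driver $B^n$. We condition on $B^{n,<\mu}$. Put
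\[
z=\sum_{\lambda\ge\mu}c_\lambda v^\lambda,\qquad g=\sum_{\lambda\ge\mu}\frac{c_\lambda}{\lambda}v^\lambda,\qquad\kappa=2\sum_{\lambda\ge\mu}\frac{c_\lambda^2}\lambda\le C\mu^{1-2H},
\]
and write $\widehat x_s=x_{t-s}$ for the reversal of a path $x$. The equation for $v$ and its reversibility give
\[
z_s\,\dif s=\dif W^+_s-\dif g_s,\qquad\widehat z_s\,\dif s=\dif W^-_s-\dif\widehat g_s ,
\]
where $W^+$ and $W^-$ are Brownian motions of variance $\kappa$ in the filtrations of $(v^\lambda)_{\lambda\ge\mu}$ and $(\widehat v^\lambda)_{\lambda\ge\mu}$ respectively.

On $\{\tau_D>t\}$ the path $\psi_s=(F_if(Y_s))_i$ is $C^1$, so it may be integrated against these processes in the Riemann--Stieltjes sense. Since $\int\widehat\psi\cdot\dif\widehat g=-\int\psi\cdot\dif g$, the terms in $g$ cancel:
\begin{equation}\label{eq:LZ}
f(Y_t)-f(Y_0)=\int_0^t\psi\cdot\dot B^{n,<\mu}\,\dif s+\frac12\int_0^t\psi\cdot\dif W^++\frac12\int_0^t\widehat\psi\cdot\dif W^- .
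\end{equation}
As $|\psi|\le1$, on the event in the statement one of the last two integrals exceeds $a$ in modulus.

For fixed $Y_0\in D$, the integral against $W^+$ agrees on $\{\tau_D>t\}$ with the It\^o integral of $\psi\mathbf 1_{[0,\tau_D)}$. It exceeds $a$ in modulus with probability at most $2e^{-a^2/2\kappa t}$, and we integrate this bound over $Y_0\in D$. For the other integral, fix the noise and change variable from $Y_0$ to $Y_t\in D$, which preserves $\vol$. For fixed $Y_t$, the path $\widehat Y$ solves an ordinary differential equation driven by $\widehat v$. So $\widehat\psi$, stopped when $\widehat Y$ leaves $D$, is adapted to the filtration of $W^-$, and the same bound applies.
\end{proof}

The low frequencies are estimated without reference to $Y$. The variable $\int_0^t|\dot B^{<\mu}|$ has mean at most $Ct\mu^{1-H}$. It is the supremum of $\int_0^te\cdot\dot B^{<\mu}$ over deterministic $e$ with $|e|\le1$. Each of these has variance at most $t^{2H}$, because the covariance $\int_0^\mu e^{-\lambda|s-s'|}\nu(\dif\lambda)$ is positive and increases with $\mu$. Borell's inequality gives
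\begin{equation}\label{eq:low}
\P\Big(\int_0^t|\dot B^{<\mu}_s|\,\dif s>Ct\mu^{1-H}+a\Big)\le\exp\big(-a^2/2t^{2H}\big).
\end{equation}
Taking $\mu\asymp1/t$ in Proposition~\ref{prop:fb} and in \eqref{eq:low}, we obtain a bound in which the vector fields do not appear.

\begin{cor}[Universal Gaussian estimate]\label{cor:gauss}
For all $D,t,a$ as above,
\[
(\vol\otimes\P)\big(\tau_D>t,\ |f(Y_t)-f(Y_0)|>a\big)\le C\,\vol(D)\exp\big(-ca^2/t^{2H}\big).
\]
\end{cor}

This alone would only allow volume growth of about $e^{r^2}$. The factor $\vol(D)$ is absent from \eqref{eq:low}, and we exploit this by choosing $\mu$ according to the volume.

\begin{thm}[Non-explosion for divergence-free equations]\label{thm:general}
Suppose that $f\ge0$ is proper and that $V(r)=\vol\{f<r\}$ satisfies \eqref{eq:test}. Then $\zeta=\infty$ holds $\vol\otimes\P$-a.e.
\end{thm}
\begin{proof}
For $k\ge1$ put $R_k=2^k$, $D_k=\{f<4R_k\}$ and $L_k=R_k\vee\log(2+V(4R_k))$. With $\varepsilon>0$ to be fixed, choose
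\[
\mu_k\asymp(L_k/R_k)^{1/H},\qquad t_k=1\wedge\varepsilon R_k\mu_k^{H-1}.
\]
Then $\sum_kt_k=\infty$. This is clear if $t_k=1$ infinitely often, which is the case if $L_k=R_k$ infinitely often. Otherwise, for large $k$, $t_k$ is at least a constant times the integral in \eqref{eq:test} over $[4R_k,8R_k]$.

Fix $T$. For $j\ge0$ call $[i2^{-j}t_k,(i+1)2^{-j}t_k]$, $i\ge0$, an interval of level $j$, and put $a_j=2^{-j/4}R_k/40$. Let $E_k$ be the event that, for some $j$ and some interval $[s,t]$ of level $j$ with $s\le T$,
\[
\tau_{D_k}>t\quad\text{and}\quad|f(Y_t)-f(Y_s)|>a_j+\int_s^t|\dot B^{<\mu_k}| .
\]
Proposition~\ref{prop:fb} applies on $[s,t]$, since $y\mapsto Y_s$ preserves $\vol$ and the noise has stationary increments. We have $\mu_k^{1-2H}t_k\le C\varepsilon R_k^2/L_k$ and $\vol(D_k)\le e^{L_k}$. So for $\varepsilon$ small enough
\[
(\vol\otimes\P)(E_k)\le\sum_{j\ge0}2^j\Big(1+\frac T{t_k}\Big)\,4e^{L_k}\exp\big(-3\cdot2^{j/2}L_k\big)\le C_{T,\varepsilon}\,L_k^{1/H}e^{-2L_k},
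\]
which is summable because $L_k\ge2^k$. Let $E_k'$ be the event that $\int_s^t|\dot B^{<\mu_k}|>R_k/4$ for some interval $[s,t]$ of level $0$ with $s\le T$. Since $t_k\mu_k^{1-H}\le\varepsilon R_k$, for small $\varepsilon$ the bound \eqref{eq:low} gives
\[
\P(E_k')\le(1+T/t_k)\exp\big(-cR_k^2/t_k^{2H}\big),
\]
which is summable because $t_k\le1$. By the Borel--Cantelli lemma, almost everywhere only finitely many of the $E_k$ and $E_k'$ occur.

Suppose that $\zeta\le T$. For large $k$ let $I_k$ be the interval between the first times at which $f(Y)$ equals $R_k$ and $2R_k$. If $|I_k|\le t_k$, then $I_k$ is covered by two intervals of level $0$. Up to its endpoints it is also a union of non-overlapping intervals, at most two of each level. Outside $E_k\cup E_k'$ this yields
\[
R_k\le2\sum_ja_j+R_k/2<R_k ,
\]
which is absurd. Hence $|I_k|>t_k$ for all large $k$, contradicting $\sum_k|I_k|\le T$.
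\end{proof}

\begin{thm}[Volume test for fractional Brownian motion]\label{thm:main}
Let $1/2\le H<1$, and let $M$ be complete and connected. Let $r$ be the distance from a fixed point, and $V(r)$ the volume of the ball of radius $r$ about it. If \eqref{eq:test} holds, then $\P_o(\zeta=\infty)=1$ for every $o\in M$. This is the case if $\mathrm{Ric}\ge-C(1+r)^{2H/(1-H)}$, and in particular if the Ricci curvature is bounded below.
\end{thm}
\begin{proof}
For $H=1/2$ the test is that of \cite{Gri86}. Let $H>1/2$. There is a smooth $\widetilde r\ge0$ with $|\widetilde r-r|\le1$ and $|\nabla\widetilde r|\le2$ \cite{GW79}. The function $f=\frac12\widetilde r\circ\pi$ is proper on $OM$, and satisfies $\sum_i(\Hor_if)^2\le1$ and $\vol\{f<s\}\le V(2s+1)$. Apply Theorem~\ref{thm:general} and then Lemma~\ref{lem:every}. Finally, under the curvature hypothesis Bishop's inequality gives $\log V(r)\le Cr^{1/(1-H)}$ for large $r$, so the integrand in \eqref{eq:test} is at least $c/r$.
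\end{proof}

\begin{expl}[Lower-dimensional drivers and torsion]
Theorem~\ref{thm:general} needs no ellipticity. Under \eqref{eq:test}, the development of a $k$-dimensional fBm, $k<m$, is therefore global for almost every initial frame. The theorem also applies to every metric connection with totally skew torsion, however fast the torsion grows, since its horizontal vector fields are again divergence-free.
\end{expl}

\begin{expl}[Equations in $\R^d$]
Let the $F_i$ be smooth and divergence-free on $\R^d$, with $|F_i(x)|\le C|x|(\log|x|)^H$ for large $|x|$. Taking $f=c\,(\log(2+|x|^2))^{1-H}$, we see that \eqref{eq:rde} a.s.\ has a global solution for almost every $y$. No bound on the derivatives of the $F_i$ is required.
\end{expl}

\section{Sharpness of the volume test}\label{sec:sharp}

\begin{thm}[Explosion on model manifolds]\label{thm:sharp}
Let $1/2<H<1$ and $\beta>0$. Let $M$ be $\R^m$ with a complete rotationally symmetric metric, whose balls about the origin have volume
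\[
V(r)=\exp\big(r^{1/(1-H)}(\log r)^\beta\big)\quad\text{for large }r .
\]
If $\beta\le H/(1-H)$, which is when \eqref{eq:test} holds, fBm on $M$ does not explode. Otherwise $\P_o(\zeta<\infty)=1$ for every $o\in M$.
\end{thm}
\begin{proof}
The first statement follows from Theorem~\ref{thm:main}. Let $\beta>H/(1-H)$, and let the initial frame have a smooth compactly supported density $p_0$. Constants may depend on $M$ and $p_0$.

The vector field $w=a(r)\partial_r$, with $a=V/V'$, is smooth and has divergence $1$. The eigenvalues of $\nabla w$ are $a'$ and $(1-a')/(m-1)$, so $\nabla w$ is bounded. Let $(\chi_k)_{k\ge0}$ be a radial partition of unity with $|\chi_k'|\le C2^{-k}$, where $\chi_0$ is supported in $\{r\le2\}$ and the other $\chi_k$ in $\{2^{k-1}\le r\le2^{k+1}\}$. Let $A_k\subseteq OM$ be the set of frames above the support of $\chi_k$. Put
\[
w_k=\chi_kw,\qquad L_k=2^{k/(1-H)}(k+1)^\beta,\qquad\mu_k\asymp(2^{-k}L_k)^{1/H}.
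\]
Then $|w_k|\le C\mu_k^{-H}$, $|\nabla w_k|\le C$ and $\log(1+\vol(A_k))\le CL_k$. Moreover $L_k/\mu_k\asymp(k+1)^{-\beta(1-H)/H}$, so that
\begin{equation}\label{eq:summable}
\sum_k\mu_k^{-1}L_k\log(k+2)<\infty .
\end{equation}

Fix a large $J$ and place the ball of radius $2^{J+2}$ in a closed manifold. Take $n$ large, and let $p_t$ be as in Lemma~\ref{lem:diss}. For $k\le J$ define
\[
s_k^2=\sum_{\mu_k\le\lambda<2\mu_k}c_\lambda^2,\quad y_k=s_k^{-2}\sum_{\mu_k\le\lambda<2\mu_k}c_\lambda v^\lambda,\quad z_k^-=\sum_{\lambda<2\mu_k}c_\lambda v^\lambda,\quad z_k^+=\sum_{\lambda\ge2\mu_k}c_\lambda v^\lambda .
\]
By \eqref{eq:bands}, $s_k\asymp\mu_k^{1-H}$, and the Gaussian vectors $s_ky_k$ and $z_k^-/s_k$ have bounded variance. A union bound shows that
\[
G_k=1+|s_ky_k|^2+|z_k^-/s_k|^2,\qquad G=\max_{k\le J}\frac{G_k}{\log(k+2)}\qquad\text{satisfy}\quad\int G\,\dif\gamma\le C .
\]
Our test functions are $\Psi_k=y_k\cdot\psi_k$, where $\psi_k(u)=u^{-1}w_k(\pi u)$. By \eqref{eq:gen},
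\[
\Gen\Psi_k=-s_k^{-2}\sum_{\mu_k\le\lambda<2\mu_k}\lambda c_\lambda v^\lambda\cdot\psi_k+y_k^i(z_k^+)^j\,\Hor_j\psi_k^i+y_k^i(z_k^-)^j\,\Hor_j\psi_k^i .
\]
Multiply by $p=p_t$ and integrate against $\gamma$. Apply Gaussian integration by parts to the factor $v^\lambda$ in the first term, $z_k^+$ in the second and $y_k$ in the third. The only derivative that does not fall on $p$ is the one falling on $z_k^-$ in the third term, and it produces $p\,\Hor_i\psi^i_k=p\dv w_k$. By the Cauchy--Schwarz inequality and \eqref{eq:bands}, the three remaining integrands are bounded by $C\,\Gamma(p)^{1/2}$ times
\[
\mu_k^{-H}s_k^{-1}\mu_k^{1/2},\qquad|y_k|\,\mu_k^{1/2-H},\qquad|z_k^-|\,s_k^{-1}\mu_k^{-1/2}
\]
respectively. Therefore
\begin{equation}\label{eq:corrector}
\Big|\int p\,(\Gen\Psi_k-\dv w_k)\,\dif\gamma\Big|\le C\,\mathbf 1_{A_k}\,\mu_k^{-1/2}\int\big(G_k\,\Gamma(p)\big)^{1/2}\dif\gamma .
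\end{equation}

Let $\delta_k=2^{-k}/(1+\vol(A_k))$. Lemma~\ref{lem:diss}, with $\Phi(0)=0$ and $\Phi'(x)=\log(1+x/\delta_k)$, gives
\[
\int_0^\infty\!\!\int\frac{\Gamma(p_t)}{p_t+\delta_k}\,\dif\mm\,\dif t\le\log\big(1+\|p_0\|_\infty/\delta_k\big)\le CL_k .
\]
The $A_k$ have bounded overlap and the $v$-marginal of $p_t\mm$ is $\gamma$, so $\sum_k\int_{A_k}(p_t+\delta_k)G\,\dif\mm\le C$. Integrate \eqref{eq:corrector} over $u$ and $t\in[0,T]$, and sum over $k\le J$. By the Cauchy--Schwarz inequality and \eqref{eq:summable}, the result is at most
\[
C\Big(\sum_k\mu_k^{-1}L_k\log(k+2)\Big)^{1/2}\,T^{1/2}\le C\sqrt T .
\]
By Dynkin's formula, $\int_0^T\!\int p_t\Gen\Psi_k\,\dif\mm\,\dif t$ is the difference of two expectations of $\Psi_k$. Each is at most $C\mu_k^{-H}s_k^{-1}\le C\mu_k^{-1}$ in modulus, which is summable. Finally $\sum_{k\le J}\dv w_k\ge\mathbf 1_{\{r<2^J\}}-C/L_J$. For the exit time $\tau_J$ from $\{r<2^J\}$ we obtain
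\[
\E[\tau_J\wedge T]\le C(1+\sqrt T)+CT/L_J ,
\]
with $C$ independent of $n$, $J$ and $T$. By Lemma~\ref{lem:approx} and lower semicontinuity the same bound holds for fBm. Letting $J\to\infty$ gives $\E[\zeta\wedge T]\le C(1+\sqrt T)$, so $\zeta<\infty$ a.s. Since $p_0$ was arbitrary, Lemma~\ref{lem:every} concludes the proof.
\end{proof}

\section{Explosion in non-negative curvature}\label{sec:cone}

\begin{thm}[Failure of Yau's theorem below $1/2$]\label{thm:cone}
There is a smooth complete surface $M$ of non-negative curvature, bi-Lipschitz to $\R^2$, such that $\P_o(\zeta<\infty)=1$ for every $H\in(1/4,1/2)$ and every $o\in M$.
\end{thm}

By Theorem~\ref{thm:main}, there is no explosion on this surface when $H\ge1/2$. The heuristic behind the construction is that planar fBm hits points exactly when $H<1/2$. A sufficiently sharp cone point, however small its angle defect, is then encircled so often that the parallel frame is randomised. Among cone points at spacing $\ell$, the development resembles a random walk with steps $\ell$ taken in time $\ell^{1/H}$. Its diffusivity $\ell^{2-1/H}$ tends to infinity as $\ell\to0$.

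\subsection{The surface}
For each $j\ge0$, tile the ring $\{j\le|x|_\infty\le j+1\}\subseteq\R^2$ by squares of side $2^{-j}$. For a square $Q$ in this ring write $\ell_Q=2^{-j}$ and $\langle Q\rangle=j+1$. Write $Q\sim Q'$ if two squares share a segment. Each $Q$ lies within $0.71\ell_Q$ of its centre, and every other centre is at distance at least $0.79\ell_Q$. If $Q\sim Q'$ and $\ell_{Q'}\le\ell_Q$, their centres are at distance $\ell_Q$ when $\ell_{Q'}=\ell_Q$, and $\sqrt{10}\,\ell_Q/4$ when $\ell_{Q'}=\ell_Q/2$.

Lift the centres to the hyperboloid $z=\sqrt{1+|x|^2}$. They form a discrete set which is $1$-dense for the hyperbolic metric. The boundary of their convex hull is thus a locally finite polyhedron, whose faces correspond to the hyperbolic Delaunay cells. It is the graph of a convex $1$-Lipschitz function, and has a vertex above each centre. Divide its height by $100$. We obtain a convex polyhedral surface of total curvature less than $10^{-3}$. We identify it with $\R^2$ by projection, which changes distances by a factor less than $1.0001$.

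Intrinsically this surface is flat away from its vertices. Let $D_Q$ be the disc of radius $0.76\ell_Q$ about the vertex in $Q$. It contains no other vertex, and by the Gauss--Bonnet theorem there are no geodesic loops. Hence $D_Q$ is a cone, with metric $\dif\rho^2+k_Q^2\rho^2\dif\theta^2$, where $\theta\in\R/2\pi\mathbb Z$ and $0.99<k_Q<1$. These discs have bounded overlap.

Choose a smooth non-decreasing function $\varphi_Q$, equal to $k_Q$ near $0$ and to $1$ on $[1,\infty)$, and affine with positive slope on $[1/2,3/4]$. Choose an integer $n_Q\ge1$ and an interval $I_Q\subseteq[1/2,3/4]$ on which $n_Q\varphi_Q/k_Q$ increases by exactly $1$. Put
\[
b_Q=n_Q/|I_Q|,\qquad\varepsilon_Q=10^{-3}e^{-b_Q}\ell_Q .
\]
The surface $M$ is obtained by giving each $D_Q$ the metric
\begin{equation}
\varphi_Q(\rho/\varepsilon_Q)^2\,\dif\rho^2+k_Q^2\rho^2\,\dif\theta^2 .
\end{equation}
This only changes the cap $\{\rho<\varepsilon_Q\}$, which meets no other disc. The new metric is smooth and bi-Lipschitz to the Euclidean one. Its curvature is non-negative, because the derivative of $k_Q\rho$ with respect to radial arclength is $k_Q/\varphi_Q$, which is non-increasing.

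Let $\mathcal R_\omega$ denote the isometry $\theta\mapsto\theta+\omega$ of $D_Q$, acting also on frames. The parallel $\rho=s$ develops into a planar circle of radius $s\varphi_Q(s/\varepsilon_Q)$. After one full turn of this circle, the parallel frame has the same position relative to $(\partial_\rho,\partial_\theta)$ as it had initially. So one turn sends
\begin{equation}\label{eq:turn}
u\longmapsto\mathcal R_\omega u,\qquad\omega=2\pi\varphi_Q(s/\varepsilon_Q)/k_Q .
\end{equation}

\subsection{Lower bounds for the Dirichlet form}
Fix $H\in(1/4,1/2)$ and put $\alpha=\frac1{2H}-1>0$. Let $q\ge0$ be a bounded smooth function of $(u,v)$, and let $\En_Q$ be the integral of $\Gamma(q)\,\dif\mm$ over $\{\pi u\in D_Q\}$. In this subsection constants depend only on $H$, and $n$ is large enough for \eqref{eq:bands2} to hold at the finitely many scales involved.

Given a scale $s\le1$, choose $\mu$ with $\mu\le s^{-1/H}<2\mu$. Put $\sigma^2=\sum_{\mu\le\lambda<2\mu}c_\lambda^2\asymp s^2$ and
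\[
Z^s_i=\sigma^{-2}\sum_{\mu\le\lambda<2\mu}c_\lambda Z_{\lambda,i}=\Hor_i+\sigma^{-2}\sum_{\mu\le\lambda<2\mu}c_\lambda\partial_{v^\lambda_i}.
\]
A \emph{move at scale $s$} along a planar curve $(e_t)_{t\in[0,1]}$, with $e_0=0$, is an integral curve of $\dot e^i_tZ^s_i$. It develops $e$ from the current frame. It also translates the coordinates $v^\lambda$ with $\mu\le\lambda<2\mu$ by a vector of norm $|e_t|/\sigma$, which is linear in $e_t$.

\begin{lem}[Cost of a move]\label{lem:move}
Let $(u_t,v+h_t)_{t\in[0,1]}$ be a move at scale $s$ with $|\dot e|\le L$, where $v$ has law $\gamma$ and is independent of the random path $(u_t,h_t)$. Suppose that, for each $t$, $|h_t|^2\le b$ and $u_t$ lies above $D_Q$ with density at most $K$. Then
\[
\E\big|q(u_1,v+h_1)-q(u_0,v+h_0)\big|\le CLs^\alpha e^{b/2}(K\En_Q)^{1/2}.
\]
\end{lem}
\begin{proof}
We have $|Z^sq|\le\sigma^{-1}\mu^{-1/2}\Gamma(q)^{1/2}\le Cs^\alpha\Gamma(q)^{1/2}$. The translate of $\gamma$ by $h$ has a density whose norm in $L^2(\gamma)$ is $e^{|h|^2/2}$. Hence
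\[
\E\,\Gamma(q)^{1/2}(u_t,v+h_t)\le e^{b/2}\big(\E\,\Gamma(q)(u_t,v)\big)^{1/2}\le e^{b/2}(K\En_Q)^{1/2},
\]
and we integrate over $t$.
\end{proof}

We describe a frame above $D_Q$ by $(\rho,\theta,\chi)$, where $\chi\in O(2)$ is its position relative to the polar frame. Then $\vol\asymp\rho\,\dif\rho\,\dif\theta\,\dif\chi$. Call a random frame \emph{$Q$-uniform} if these three coordinates are independent and uniform, with $\rho\in[0.7\ell_Q,0.75\ell_Q]$. Put $m_Q=\E\,q(u,v)$, where $u$ is $Q$-uniform and $v$ is independent with law $\gamma$.

The next lemma is the essential step. Its constant does not depend on the angle defect at the vertex.

\begin{lem}[Rotation about a vertex]\label{lem:rot}
Let $u$ be $Q$-uniform, $\omega$ a uniform angle and $v$ of law $\gamma$, all independent. Then $\E|q(\mathcal R_\omega u,v)-q(u,v)|\le C\ell_Q^\alpha\En_Q^{1/2}$.
\end{lem}
\begin{proof}
Write $\ell=\ell_Q$ and $\varepsilon=\varepsilon_Q$. With $A\ge2$ to be chosen, put $s_j=A^{-j}\ell$, and let $J$ be the first index with $s_J\le\varepsilon$. Let $S$ be uniform in $\varepsilon I_Q$ and independent of $(u,v)$. Starting from $u=(\rho,\theta,\chi)$, perform the following moves, each with the radius or the angle varying linearly in $t$.
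\begin{enumerate}
\item At stage $j=0,\dots,J-1$, move radially at scale $s_j$ from radius $A^{-j}\rho$ to $A^{-j-1}\rho$.
\item At stage $J$, move at scale $\varepsilon$, first radially to radius $S$ and then along the parallel for $n_Q$ full turns of the developed circle.
\item Retrace the planar curves of the radial moves in reverse order, each at its own scale.
\end{enumerate}
The net planar displacement at each scale is zero, so $v$ is restored. By \eqref{eq:turn} the final frame is $\mathcal R_\omega u$, with $\omega=2\pi n_Q\varphi_Q(S/\varepsilon)/k_Q$. This angle is uniform by the choice of $I_Q$.

The scales $s_0,\dots,s_{J-1}$ translate disjoint sets of coordinates of $v$, and each stage contributes a translation of bounded norm. So $|h|^2\le C_0(j+1)$ during stage $j\le J$, with $C_0$ independent of $A$. Fix $A$ such that $A^\alpha\ge e^{C_0}$; from now on constants may depend on it. Throughout the moves, $\theta$ and $\chi$ remain uniform and independent of the radius.

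During stage $j<J$ we may take $L=s_j$ and $K=Cs_j^{-2}$ in Lemma~\ref{lem:move}. The cost is at most
\[
Cs_j^\alpha A^{j\alpha/2}\En_Q^{1/2}=CA^{-j\alpha/2}\ell^\alpha\En_Q^{1/2},
\]
which is summable in $j$. During stage $J$ the radius is at least $c\varepsilon$, and is a convex combination of two independent variables with densities at most $C/(\varepsilon|I_Q|)$. We may thus take $L=Cn_Q\varepsilon$ and $K=C/(\varepsilon^2|I_Q|)$. Since $A^J\le A\ell/\varepsilon$, the cost is at most
\[
Cb_Q\,\varepsilon^\alpha(\ell/\varepsilon)^{\alpha/2}\En_Q^{1/2}\le Cb_Qe^{-\alpha b_Q/2}\ell^\alpha\En_Q^{1/2}\le C\ell^\alpha\En_Q^{1/2}.
\]
The return journey satisfies the same bounds.
\end{proof}

\begin{lem}[Comparison of averages]\label{lem:compare}
If $Q\sim Q'$, then
\begin{equation}\label{eq:jump}
|m_Q-m_{Q'}|\le C\ell_Q^\alpha(\En_Q+\En_{Q'})^{1/2}.
\end{equation}
Moreover, for every $\eta\ge1$,
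\begin{equation}\label{eq:cell}
\int_{\{\pi u\in Q\}}q\,\dif\mm\le C\ell_Q^2\big(\eta\,m_Q+\eta^{-3}\|q\|_\infty+\ell_Q^\alpha\En_Q^{1/2}\big).
\end{equation}
\end{lem}
\begin{proof}
Join the two vertices by a shortest segment on the polyhedron, of length $d$. Let $\rho$ and $\rho'$ be independent and uniform in $[0.7\ell_Q,0.75\ell_Q]$ and $[0.7\ell_{Q'},0.75\ell_{Q'}]$. From the distances between centres listed above, the Euclidean triangle with sides $d,\rho,\rho'$ is uniformly non-degenerate and has acute angles at its base $d$. Erect its altitude from the segment, on a fixed side. The altitude lies in both cones, so its endpoint $x$ has radial coordinate $\rho$ in $D_Q$ and $\rho'$ in $D_{Q'}$. The density of $x$ is at most $C\ell_Q^{-2}$.

Let $u$ be a uniform frame above $x$. Its law is at most $C$ times the $Q$-uniform law, and $\mathcal R_\omega u$ is $Q$-uniform. Lemma~\ref{lem:rot} therefore gives $|\E\,q(u,v)-m_Q|\le C\ell_Q^\alpha\En_Q^{1/2}$. The same holds for $Q'$, and \eqref{eq:jump} follows.

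For \eqref{eq:cell}, let $u_0$ have law proportional to $\rho\,\dif\rho\,\dif\theta\,\dif\chi$ on $\{\rho\le0.75\ell_Q\}$, a set which contains $Q$. Move it radially, at scale $\ell_Q$, to an independent radius which is uniform in $[0.7\ell_Q,0.75\ell_Q]$. The density of $u_t$ is at most $C\ell_Q^{-2}$, as one sees by conditioning on the final radius if $t\le1/2$ and on the initial radius if $t\ge1/2$. The cost of the move is thus at most $C\ell_Q^\alpha\En_Q^{1/2}$. At the end $u_1$ is $Q$-uniform and $|h_1|\le C$. We have $\E\,q(u_1,v+h_1)=\E[q(u_1,v)g]$, where $g=e^{h_1\cdot v-|h_1|^2/2}$. Since $g\le\eta+\eta^{-3}g^4$ and $\E g^4\le C$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Let the initial frame have a smooth compactly supported density $p_0$, on which constants may now depend. Fix large integers $R<R'$, and place the part of $M$ with $|x|_\infty<R'+2$ in a closed surface. Take $n$ large, let $p_t$ be as in Lemma~\ref{lem:diss}, and put $q=T^{-1}\int_0^Tp_t\,\dif t$. Then $\int q\,\dif\mm=1$ and $q\le C$. Taking $\Phi(x)=x^2$ and using the convexity of $\Gamma$, we find $\sum_Q\En_Q\le C/T$. Here and below we only sum over squares with $\langle Q\rangle\le R'$.

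The hypothesis $H<1/2$ enters once more, through
\begin{equation}\label{eq:finite}
\sum_Q\langle Q\rangle^4\ell_Q^{2+2\alpha}\le C\sum_{j\ge0}(j+1)^5\,4^j\,2^{-j/H}<\infty .
\end{equation}
Let $\overline m$ be the function equal to $m_Q$ on each $Q$. By the bounded overlap of the discs, its integral over $[-R',R']^2$ is at most $C$. Take $x\in[-R,R]^2$ with $x_1\ge0$, and $x_1'\in[R,R']$. Then $\overline m(x)$ is at most $\overline m(x_1',x_2)$ plus the sum of the absolute jumps of $\overline m$ along the horizontal segment joining the two points. Along this segment $\langle Q\rangle$ is non-decreasing. Average over $x_1'$, multiply by the value of $\langle Q\rangle$ at $x$, and integrate over $x$. Treating $x_1\le0$ symmetrically, we obtain
\[
\sum_{\langle Q\rangle\le R}\langle Q\rangle\ell_Q^2m_Q\le C\sum_{Q\sim Q'}\langle Q\rangle^2\ell_Q|m_Q-m_{Q'}|+\frac{CR^2}{R'-R}\le\frac C{\sqrt T}+\frac{CR^2}{R'-R}.
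\]
The second inequality follows from \eqref{eq:jump}, \eqref{eq:finite} and the Cauchy--Schwarz inequality.

Let $\tau_R$ be the exit time from $\{|x|_\infty<R\}$, and let $\Lambda\ge1$. Summing \eqref{eq:cell} with $\eta=\Lambda\langle Q\rangle$, and using $\sum_Q\ell_Q^2\langle Q\rangle^{-3}\le C$, gives
\[
\frac{\E[\tau_R\wedge T]}T\le\sum_{\langle Q\rangle\le R}\int_{\{\pi u\in Q\}}q\,\dif\mm\le C\Lambda\Big(\frac1{\sqrt T}+\frac{R^2}{R'-R}\Big)+\frac C{\Lambda^3}.
\]
The constant is independent of $n$, $R$, $R'$, $T$ and $\Lambda$. By Lemma~\ref{lem:approx} and lower semicontinuity, the bound on the exit time holds for fBm on $M$. Now let $R'$, $R$, $T$ and $\Lambda$ tend to infinity, in this order. We find $\P(\zeta=\infty)=0$. Since $p_0$ was arbitrary, Lemma~\ref{lem:every} concludes the proof.
\end{proof}

\section*{Conclusions and further directions}

For $H\ge1/2$, global existence of fractional Brownian motion on a manifold is guaranteed by volume growth alone, and hence by Ricci curvature. For $1/4<H<1/2$, neither Euclidean volume growth nor a lower bound on sectional curvature is enough.

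Several questions remain. We have shown that \eqref{eq:test} is necessary only within the family of Theorem~\ref{thm:sharp}. The factor $\log(k+2)$ in \eqref{eq:summable} would have to be removed to obtain an exact converse on all sufficiently regular model manifolds. Corollary~\ref{cor:gauss} is uniform over manifolds but averaged over the starting point. A pointwise version under a Ricci lower bound would be the analogue of Laplacian comparison, and a step towards fBm on Ricci limit spaces. Finally, we have not treated the integration by parts formula proposed in \cite{ABCR22}. Theorem~\ref{thm:main} provides the measure on path space that it requires for $H\ge1/2$. Theorem~\ref{thm:cone} shows that for $H<1/2$ even the existence of that measure needs more than a lower bound on curvature.

\end{document}
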